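\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{stan}[equation]{Standing assumption}
\numberwithin{equation}{section}

\def\N{\mathbb N}\def\Z{\mathbb Z}
\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cV{\mathcal V}\def\cX{\mathcal X}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\id}{id}
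\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\coker}{Coker}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\op}{\mathrm{op}}\newcommand{\aha}{\mathrm{Alg}_\ell}

\begin{document}

\title[A Kirchberg--Phillips theorem for quasi-free algebras]{Bivariant algebraic $K$-theory and a Kirchberg--Phillips theorem for quasi-free algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be a field and let $A$ and $B$ be central, purely infinite simple, finitely presented quasi-free $\ell$-algebras. Assume that both admit a good smooth compactification. We prove that every class in the bivariant algebraic $K$-group $kk(A,B)$ is induced by a nonzero algebra homomorphism, unique up to $M_2$-homotopy. It follows that $A$ and $B$ are polynomially homotopy equivalent if and only if there is a $kk$-equivalence between them which preserves the class of the unit. No universal coefficient theorem is assumed. The result was known for Leavitt path algebras. Our hypotheses also cover the central purely infinite simple finite universal localizations of finite dimensional hereditary algebras over a perfect field, as well as algebras whose $K_0$ is the Jacobian of a curve. We also prove that $kk(A,-)$ commutes with filtered colimits for every finitely presented quasi-free algebra $A$.
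\end{abstract}
\maketitle

\section{Introduction}

Let $\ell$ be a field, $\aha$ the category of $\ell$-algebras and $j:\aha\to kk$ the bivariant $K$-theory of Corti\~nas and Thom \cite{ct}. This theory and its hermitian extension $kk^h$, due to Corti\~nas and Vega \cite{cv}, are modelled on Kasparov's $KK$. The Kirchberg--Phillips theorem \cite{kp,phi} says that $KK$, together with the class of the unit, classifies the unital separable \emph{nuclear} purely infinite simple $C^*$-algebras. One would like to know what $kk$ classifies.

So far the answers concern graph algebras. Corti\~nas and Montero \cite{cm2} classified the purely infinite simple Leavitt path algebras of finite graphs up to polynomial homotopy. There is an involution preserving version \cite{cinv}, which rests on $kk^h$, and a graded one \cite{arn}; see \cite{ch} for a survey. These proofs use the generators and relations given by the graph, and a universal coefficient theorem. Here we show that both can be dispensed with, and that the role of nuclearity can be played by quasi-freeness.

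A unital algebra $A$ is \emph{quasi-free} \cite{cq} if $\Omega^1A=\ker(A\otimes A\to A)$ is a projective bimodule. Such algebras are regarded as smooth affine noncommutative curves. A \emph{good compactification} of $A$ exhibits $\Perf A$ as the complement of finitely many points in a smooth and proper category (Definition \ref{defi:good}). Smooth affine curves over a perfect field have one. So do all universal localizations of finite dimensional hereditary algebras over such a field at finitely many maps, and in particular the Leavitt path algebras of finite graphs (Examples \ref{ex:curve} and \ref{ex:loc}).

Two homomorphisms $A\to B$ are \emph{$M_2$-homotopic} if their composites with the corner inclusion $B\to M_2B$ are polynomially homotopic. Write $[A,B]_{M_2}$ for the set of classes. A unital algebra is \emph{central} if its center is $\ell$. Our main result, proved in Section \ref{sec:main}, is the following.

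\begin{thm}\label{intro:main}
Let $A$ and $B$ be central, purely infinite simple, finitely presented quasi-free algebras admitting good compactifications, and let $\xi\in kk(A,B)$ be an isomorphism. Then $\xi=j(f)$ for an $M_2$-homotopy equivalence $f:A\to B$. If $\xi$ maps $[1_A]$ to $[1_B]$, then $f$ may be chosen to be a unital polynomial homotopy equivalence.
\end{thm}

It follows from an existence and uniqueness theorem, which for Leavitt path algebras $A$ is due to Corti\~nas and Montero \cite[Theorem 1.8]{cm2}. We call a unital algebra $B$ \emph{geometrically $K$-regular} if $B\otimes C$ is $K$-regular for every smooth commutative algebra $C$. Quasi-free algebras have this property.

\begin{thm}\label{intro:bij}
Let $A$ be a simple, finitely presented quasi-free algebra with a good compactification. Let $B$ be central, purely infinite simple and geometrically $K$-regular. Then $j$ induces a bijection
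\[
[A,B]_{M_2}\setminus\{0\}\overset{\cong}{\longrightarrow}kk(A,B).
\]
\end{thm}

For universal localizations the invariant can be made explicit. Put
\[
\bar K_1(A)=\coker(K_0(A)\otimes_\Z\ell^\times\to K_1(A)).
\]

\begin{coro}\label{intro:loc}
Let $\ell$ be algebraically closed. Let $A$ and $B$ be central purely infinite simple algebras, each Morita equivalent to a universal localization of a finite dimensional hereditary algebra at finitely many maps. Then $A$ and $B$ are unitally homotopy equivalent if and only if
\[
(K_0(A),[1_A],\bar K_1(A))\cong (K_0(B),[1_B],\bar K_1(B)).
\]
\end{coro}

The algebras of Theorem \ref{intro:main} form a much larger class. For a smooth projective curve $X$ with two rational points, we construct one of them with $K_0=\Pic^0(X)$ (Proposition \ref{prop:jac}). If $\ell=\mathbb C$ and $X$ has positive genus, this group is uncountable, so the algebra is not $kk$-equivalent to the Leavitt path algebra of any countable graph. Our methods also give a finiteness theorem which needs neither simplicity nor a compactification.

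\begin{thm}\label{intro:compact}
If $A$ is finitely presented and quasi-free, then $kk(A,-)$ commutes with filtered colimits of algebras.
\end{thm}

We do not know whether every finitely presented quasi-free algebra has a good compactification. In Theorems \ref{intro:main} and \ref{intro:bij} this hypothesis is used only through Corollary \ref{coro:reg}. We do not treat involutions, nor classification up to isomorphism.

The article has the following structure. Section \ref{sec:prelis} fixes notation and proves an algebraic form of Kirchberg's approximation of maps by compressions \cite{kp}. Section \ref{sec:pert} contains our main tool: a derivation of a quasi-free algebra can be truncated, and a suitably truncated derivation integrates to a polynomial homotopy. In Section \ref{sec:emb} we deduce substitutes for Kirchberg's embedding theorem and for Voiculescu's absorption theorem \cite{voi}. Section \ref{sec:cycles} introduces Kasparov cycles, in the form of Cuntz' quasi-homomorphisms. In Section \ref{sec:dual} we relate them to $kk$ by means of an algebraic version of Paschke's dual algebra \cite{pas}. The stabilization used there follows the proof that $kk(\ell,-)=KH_0$ in \cite{ct,cv}. Section \ref{sec:comp} shows that a good compactification makes this stabilization unnecessary. It uses functors into Calkin categories, which Efimov \cite{efi} has used to compute morphisms of localizing motives. The classification is proved in Section \ref{sec:main}, and the algebras attached to curves are constructed in Section \ref{sec:jac}.

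\section{Preliminaries}\label{sec:prelis}

\subsection{Algebras and bivariant $K$-theory}\label{subsec:kk}
Algebras and homomorphisms need not be unital, but quasi-free and purely infinite simple algebras are unital by convention. Unadorned tensor products are over $\ell$. We write $\tilde B$ for the unitalization, $\iota:B\to M_\infty B$ for the corner inclusion, and
\[
P=t\ell[t],\qquad \Omega=t(1-t)\ell[t],\qquad \sigma=(z-1)\ell[z,z^{-1}].
\]
We abbreviate $P\otimes B$ to $PB$, and so on. The following facts will be used.

A functor from $\aha$ to an abelian category which is additive, half exact, homotopy invariant and $M_\infty$-stable extends uniquely to a homological functor on $kk$ \cite[Theorem 6.6.6]{ct}. Applying this to a category of arrows, we see that a natural transformation between two such functors is also natural on $kk$. We have $j(\sigma\Omega)\cong j(\ell)$ and $kk(\ell,B)=KH_0(B)$ \cite[Sections 7 and 8]{ct}. Moreover $KH_i(B)=\colim_mK_{i-m}(\Omega^mB)$, where the transition maps are the boundary maps of the extensions $\Omega C\to PC\to C$ \cite[Section 5]{friendly}. Two homomorphisms $A\to D$ which agree modulo an ideal $I$ define a class in $kk(A,I)$; this class is natural, homotopy invariant and additive for orthogonal sums \cite[Proposition 3.4]{cm1}.

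A unital algebra $B$ is \emph{properly infinite} if it has elements $s_n,t_n$ $(n\ge1)$ with $t_ms_n=\delta_{mn}$. In this case there is a homomorphism
\[
\gamma:M_\infty B\to B,\qquad \gamma(E_{mn}\otimes b)=s_mbt_n.
\]
An $M_2$-stable functor $F$ sends conjugation by an isometry to the identity \cite[Proposition 2.2.6]{friendly}. Hence $F(\gamma\iota)=\id$, and $F\circ M_\infty$ is $M_\infty$-stable.

Let $R$ and $B$ be unital. A \emph{representation} of $R$ over $B$ is a right $B$-module $M$ with a unital homomorphism $R\to\End_B(M)$. Two representations on $M$ are \emph{homotopic} if they are joined by a finite chain of representations on $M[t]$ over $B[t]$.

\subsection{Quasi-free algebras}\label{subsec:qf}
Let $R$ be quasi-free and $C$ smooth commutative. Then $R\otimes C$ is coherent \cite{bz} and has finite global dimension. The same applies to its polynomial rings, so it is $K$-regular \cite[Example 1.4]{kh}. Thus $R$ is geometrically $K$-regular.

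Assume that $R$ is also finitely presented, with generators $x_1,\dots,x_n$. Let $R_s$ be the span of the words of length at most $s$. The elements $dx_h$ generate the projective bimodule $\Omega^1R$. So by the dual basis lemma there are derivations $\partial_h:R\to R\otimes R$ with the following property. For a bimodule $M$ and $m\in M^n$, let $\delta_m:R\to M$ be the sum over $h$ of the composites of $\partial_h$ with $a\otimes b\mapsto am_hb$. Then every derivation $\delta:R\to M$ equals $\delta_m$ for $m_h=\delta(x_h)$. We write these formulas as
\begin{equation}\label{eq:proj}
\delta_m(x_j)=\sum a\,m_h\,b,\qquad \delta(x_j)=\sum a\,\delta(x_h)\,b,
\end{equation}
where the sums run over $h$ and over the terms $a\otimes b$ of $\partial_h(x_j)$. The point is that $\delta_m$ is a derivation for \emph{every} $m$. We fix $c\ge1$ such that all $a$ and $b$ in \eqref{eq:proj} lie in $R_c$ and all defining relations of $R$ have degree at most $c$.

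\subsection{Purely infinite simple algebras}
A nonzero unital algebra $B$ is \emph{purely infinite simple} if it is not a division ring and for each $b\ne0$ there are $x,y$ with $xby=1$. By \cite{agp}, $B$ is then properly infinite, any nonzero finitely generated projective module contains any other as a direct summand, and two nonzero ones are isomorphic if they have the same class in $K_0(B)$.

\begin{lem}\label{lem:dense}
Let $B$ be central purely infinite simple and let $M,Q$ be finitely generated projective $B$-modules. Let $U\subset\End_B(M)$ be a finite dimensional subspace and $g:U\to\End_B(Q)$ a linear map. Then there are $B$-linear maps $i:Q\to M$ and $r:M\to Q$ such that $rui=g(u)$ for all $u\in U$.
\end{lem}
\begin{proof}
Both modules are summands of $B$, so we may assume $M=Q=B$. We begin with two observations.

a) \emph{For each finite dimensional $D\subset B$ there are a right invertible $t$ and a left invertible $s$ with $tDs=0$.} If $xdy=1$, then $t=t_1x$ and $s=ys_2$ satisfy $tds=0$. Now use induction on $\dim D$.

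b) \emph{For each $b\in B$ there are $x,y$ with $xy=1$ and $xby\in\ell$.} We may assume $b\notin\ell$. A simple ring with a nontrivial idempotent is generated by its idempotents. As $b$ is not central, there is an idempotent $e$ with $(1-e)be\neq0$. Choose $x'\in B(1-e)$ and $y\in eB$ with $x'by=1$. Then $x=x'b-(x'b^2y)x'$ satisfies $xy=1$ and $xby=0$.

Let $0\ne u_0\in U$. Choose $x,y$ with $xu_0y=1$ and apply b) successively to the images of a basis of $U$. We obtain a functional $U\to\ell$ of the form $u\mapsto xuy$ which is $1$ on $u_0$. Hence such functionals span $U^*$, and we can write $g(u)=\sum_\nu g_\nu x_\nu uy_\nu$ with $g_\nu\in B$ and $x_\nu Uy_\nu\subset\ell$.

For each pair $\mu\ne\nu$ in turn, apply a) to $x_\mu Uy_\nu$ and choose $t',s'$ with $tt'=s's=1$. Replace $(x_\mu,y_\mu)$ by $(tx_\mu,y_\mu t')$ and $(x_\nu,y_\nu)$ by $(s'x_\nu,y_\nu s)$. The functionals do not change, and in the end $x_\mu Uy_\nu=0$ for all $\mu\neq\nu$. Take $r=\sum g_\nu x_\nu$ and $i=\sum y_\nu$.
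\end{proof}

\section{Perturbation of representations}\label{sec:pert}

In this section $R$ and $c$ are as in Subsection \ref{subsec:qf}, and all representations are over a fixed unital algebra $B$.

\begin{lem}\label{lem:move}
Let $(M,\phi)$ be a representation and let $m_1,\dots,m_n\in\End_B(M)$ satisfy $m_h\phi(R_{3c})m_j=0$ for all $h,j$. Then $x_j\mapsto\phi(x_j)-t\delta_m(x_j)$ defines a representation on $M[t]$.
\end{lem}
\begin{proof}
Expand a defining relation in powers of $t$. The constant and linear terms vanish because $\phi$ is a homomorphism and $\delta_m$ is a derivation. Every other term has a factor $\delta_m(x_h)\phi(w)\delta_m(x_j)$ with $w\in R_c$, which is zero by \eqref{eq:proj}.
\end{proof}

Let $(V,\rho)$ be a representation; we often write $a$ for $\rho(a)$. For $e,q\in\End_B(V)$, put
\[
e\ll q\iff qae=ae\ \text{ and }\ eaq=ea\quad(a\in R_{5c}).
\]
If $B=\ell$, any finite set of finite rank operators has an idempotent two-sided unit of finite rank. Hence for each $e$ of finite rank there is a finite rank idempotent $q\gg e$.

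\begin{defi}
A \emph{chart} from $(V,\rho)$ to $(M,\phi)$ over $e\in\End_B(V)$ is a pair of $B$-linear maps $i:V\to M$ and $r:M\to V$ such that
\begin{equation}\label{eq:chart}
\phi(a)ie=iae,\qquad er\phi(a)=ear,\qquad riae=ae\qquad(a\in R_c).
\end{equation}
A tuple $k=(k_1,\dots,k_n)$ in $\End_B(V)$ is \emph{supported on $e$} if $ek_j=k_je=k_j$ for all $j$.
\end{defi}

We write $\rho+k$ for the tuple $(\rho(x_j)+k_j)_j$.

\begin{lem}\label{lem:transplant}
Let $(i,r)$ be a chart over $e$ and let $k$ be supported on $e$. Then for every word $w$ of length at most $c$,
\begin{equation}\label{eq:transplant}
w(\phi+ikr)=w(\phi)+i\big(w(\rho+k)-w(\rho)\big)r.
\end{equation}
In particular, if $\rho+k$ defines a representation, then so does $\phi+ikr$.
\end{lem}
\begin{proof}
Expand the left hand side. By \eqref{eq:chart}, each term other than $w(\phi)$ is of the form
\[
\phi(w_0)\,ik_{j_1}r\,\phi(w_1)\cdots ik_{j_s}r\,\phi(w_s)=i\,w_0k_{j_1}w_1\cdots k_{j_s}w_s\,r.\qedhere
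\]
\end{proof}

Note that the proof of \eqref{eq:transplant} uses \eqref{eq:chart} only for words shorter than $w$, and does not use that the $\phi(x_j)$ satisfy the relations of $R$.

\begin{lem}\label{lem:surgery}
Let $(V,\rho)$ and $(M,\phi)$ be representations, and let $e\ll q'\ll q\ll p$ in $\End_B(V)$. Suppose that $i:V\to M$ and $r:M\to V$ satisfy
\[
r\phi(a)i=pap\qquad(a\in R_{5c}).
\]
Then $\phi$ is homotopic to a representation $\phi''$ for which $(i,r)$ is a chart over $e$. Moreover each $\phi''(x_j)-\phi(x_j)$ lies in the span of $\phi(R_{c+1})\,i\End_B(V)r\,\phi(R_{c+1})$.
\end{lem}
\begin{proof}
The map $d(a)=\phi(a)i-ia$ is a derivation $R\to\Hom_B(V,M)$. Put $m_j=d(x_j)qr$. For $a\in R_{5c-1}$ we have
\[
r\phi(a)m_j=(pax_jpq-papx_jq)r=0.
\]
So Lemma \ref{lem:move} gives a homotopy from $\phi$ to a representation with $\phi'(x_j)=\phi(x_j)-\delta_m(x_j)$. Furthermore $r\phi(R_{4c-1})\delta_m(x_j)=0$, whence $r\phi'(a)=r\phi(a)$ for $a\in R_{4c}$. For $w\in R_c$, formula \eqref{eq:proj} gives
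\[
\delta_m(x_j)iwq'=\sum\phi(a)d(x_h)\,qpbp\,wq'=\sum\phi(a)d(x_h)b\,wq'=d(x_j)wq'.
\]
Thus $\phi'(x_j)iwq'=ix_jwq'$, and by induction
\begin{equation}\label{eq:left}
\phi'(a)iq'=iaq'\qquad(a\in R_c).
\end{equation}

Now repeat the argument on the other side, with $d'(a)=r\phi'(a)-ar$ and $m'_j=iq'd'(x_j)$. For $a\in R_{4c-1}$,
\[
m'_j\phi'(a)i=i(q'px_jap-q'x_jpap)=0.
\]
We obtain a homotopy from $\phi'$ to a representation with $\phi''(x_j)=\phi'(x_j)-\delta_{m'}(x_j)$, where $\delta_{m'}$ is formed using $\phi'$. As before, $\phi''(a)i=\phi'(a)i$ for $a\in R_{3c}$. Together with \eqref{eq:left} and $q'e=e$, this gives the first identity of \eqref{eq:chart}. For $w\in R_c$,
\[
ewr\,\delta_{m'}(x_j)=\sum ew\,pap\,q'd'(x_h)\phi'(b)=ew\,d'(x_j),
\]
which gives the second. The third holds because $ri=p^2$. The last assertion follows from the formulas for $\delta_m$ and $\delta_{m'}$, from \eqref{eq:left}, and from the equality of $r\phi'$ and $r\phi$ on $R_{c+1}$.
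\end{proof}

\section{Embeddings and absorption}\label{sec:emb}

\begin{stan}\label{stan}
From now on $A$ is a nonzero finitely presented quasi-free algebra. Unless stated otherwise, $R=\tilde A\cong A\times\ell$. This algebra is again finitely presented and quasi-free. We take its generators $x_j$ in $A$, so that its relations have no constant term.
\end{stan}

\begin{prop}\label{prop:embed}
There is a nonzero homomorphism from $A$ to any nonzero properly infinite algebra $B$.
\end{prop}
\begin{proof}
The idea is to reproduce a fixed finite piece of the regular representation inside finitely many copies of that same piece, and then to iterate along a tree.

We work over $\ell$. Let $V=A$ with the left regular action $\rho$. Choose finite rank idempotents $p_0\ll e\ll q'\ll q\ll p$ such that $p_0$ is the identity on $R_{5c}1_A$. Let $m=\dim pV$ and $M=V\otimes pV\cong V^m$, with the action $\rho^m$ on the first factor. Define
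\[
i(v)=1_A\otimes pv,\qquad r(v\otimes v')=p(p_0(v)\,v').
\]
Then $r\rho^m(a)i=pap$ for $a\in R_{5c}$. Letting $p_0$ and $e$ act on the first factor of $M$, we also have $i=p_0i$ and $r=rp_0$. By Lemma \ref{lem:surgery} there is a representation $\phi''$ on $M$, differing from $\rho^m$ by a tuple supported on $e$, for which $(i,r)$ is a chart over $e$.

Let $Z$ be a copy of $p_0M$ on which $A$ acts by zero. On $Z\oplus V^m$ put $\rho'=0\oplus\rho^m$ and $e'=1\oplus e$. Let $u$ be the involution which exchanges $Z$ and $p_0M$ and fixes $(1-p_0)M$. Then $\pi=u(0\oplus\phi'')u$ has the form $\rho'+k$ with $k$ supported on $e'$, since $p_0\ll e$. Replace $(i,r)$ by $(ui,ru)$. This is a chart from $\rho$ to $\pi$ over $e$, where now $i$ takes values in $Z$ and $r$ vanishes on $V^m$.

Let $T=\bigoplus_\alpha Z_\alpha$ be a sum of copies of $Z$ indexed by the words in $1,\dots,m$. Sorting by the first letter gives $T=Z\oplus T^m$. Regard $i$ and $r$ as maps $V\to T$ and $T\to V$ through the summand of the empty word. Put
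\[
I=1\oplus i^m:Z\oplus V^m\to T,\qquad J=1\oplus r^m:T\to Z\oplus V^m.
\]
The operator $Ik_jJ$ acts on $Z_\emptyset\oplus\bigoplus_lZ_l$. Let $\psi_j$ be the sum over all $\alpha$ of its copies on $Z_\alpha\oplus\bigoplus_lZ_{\alpha l}$. Then
\[
\psi_j=(0\oplus\psi_j^m)+Ik_jJ.
\]
We claim that $(i,r)$ satisfies \eqref{eq:chart} for $\psi$ and all words of length at most $c$. This is clear for the empty word. Assume it for the words shorter than a nonempty word $w$. Then $(I,J)$ satisfies \eqref{eq:chart} from $\rho'$ to $0\oplus\psi^m$, over $e'$, for those words. So \eqref{eq:transplant} gives
\begin{equation}\label{eq:tree}
w(\psi)=(0\oplus w(\psi)^m)+I(\pi(w)-\rho'(w))J.
\end{equation}
Since $i$ takes values in $Z$, we get $w(\psi)ie=I\pi(w)ie=iwe$. Similarly $er\,w(\psi)=ewr$. This proves the claim, and \eqref{eq:tree} for all nonempty words of length at most $c$.

If $w$ is a defining relation, \eqref{eq:tree} reads $w(\psi)=0\oplus w(\psi)^m$. By induction on the length of $\alpha$, $w(\psi)$ vanishes on every $Z_\alpha$. Hence $\psi$ defines a homomorphism on $A$. It is nonzero because $r\psi_ji(1_A)=x_j$.

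Finally, $\psi_j\in\End(Z)\otimes C_m$, where $C_m$ is generated by the operators $\alpha\mapsto\alpha l$ and their transposes. This is the Cohn algebra, a subalgebra of the simple algebra $L_\infty=\ell\langle s_n,t_n\rangle/(t_hs_n-\delta_{hn})$. As $L_\infty$ and $M_\infty B$ embed in $B$, so does $\End(Z)\otimes C_m$.
\end{proof}

Let $\cV(A,B)$ be the set of representations of $A$ on nonzero finitely generated projective $B$-modules, modulo isomorphism and homotopy. It is a commutative semigroup under direct sum.

\begin{prop}\label{prop:group}
If $A$ is simple and $B$ is central purely infinite simple, then $\cV(A,B)$ is a group.
\end{prop}
\begin{proof}
It is nonempty by Proposition \ref{prop:embed}. So it suffices to show that for representations $\phi$ and $g$ there is $h$ with $[\phi]=[g]+[h]$. Here we take $R=A$. As $\phi$ is injective, Lemma \ref{lem:dense} gives $i,r$ with $r\phi(a)i=(g\oplus g)(a)$ for $a\in R_{5c}$. Apply Lemma \ref{lem:surgery} with $e=q'=q=p=1$. It shows that $\phi$ is homotopic to a representation having $g\oplus g$ as a direct summand.
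\end{proof}

\section{Cycles}\label{sec:cycles}

Let $V$ be a left $R$-module of at most countable dimension, with action $\rho$. For $B\in\aha$ put $V_B=V\otimes B$ and
\[
\cL(V,B)=\Hom_\ell(V,V_B)\supset\cF(V,B)=V\otimes\Hom_\ell(V,B)\supset V\otimes V^*\otimes B.
\]
Then $\cL(V,B)$ is an algebra, equal to $\End_B(V_B)$ if $B$ is unital. The subspace $\cF(V,B)$ is the ideal of those operators whose image lies in $W_B$ for some finite dimensional $W\subset V$.

Let $B$ be unital. A \emph{cycle} over $B$ consists of such a module $V$ and a representation $\pi=\rho+k$ of $R$ on $V_B$ with all $k_j\in\cF(V,B)$. It is \emph{finite} if all $k_j\in V\otimes V^*\otimes B$, and \emph{trivial} if $k=0$. Homotopies are cycles over $B[t]$. Let $G(B)$ be the set of cycles modulo homotopy, isomorphisms of the modules $V$, and addition of trivial cycles. It is a commutative monoid; write $G^\times(B)$ for its group of invertible elements. Any homomorphism $f$ between unital algebras, unital or not, acts by $\rho+k\mapsto\rho+f(k)$. A homomorphism $f:A\to M_NB$ is itself a cycle on $\ell^N$, with $\rho(A)=0$. We write $\{f\}$ for its class.

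\begin{lem}\label{lem:finite}
Every cycle is homotopic to a finite one. Two finite cycles which are homotopic are homotopic through finite cycles.
\end{lem}
\begin{proof}
Let the $k_j$ have image in $W_B$, and let $p\in V\otimes V^*$ be the identity on $R_{3c}W$. Put $m_j=k_j(1-p)$. Since $\pi(R_s)W_B\subset(R_sW)_B$, Lemma \ref{lem:move} gives a homotopy of cycles from $\pi$ to a cycle with $\pi^p(x_j)=\pi(x_j)-\delta_m(x_j)$.

For $b\in R_c$ we have $(1-p)\pi(b)=(1-p)\rho(b)$. Moreover $\pi-\rho$ is a derivation, for the left action by $\pi$ and the right action by $\rho$. Hence \eqref{eq:proj} gives
\[
\pi^p(x_j)=\rho(x_j)+\sum\pi(a)k_hp\rho(b).
\]
So $\pi^p$ is finite. If $k_jp=k_j$ for all $j$, then $\pi^p=\pi$. For the second assertion, apply the construction to a whole chain of homotopies, with a single $p$ which leaves the two ends unchanged.
\end{proof}

Since $R$ is finitely presented, it follows that $G$ and $G^\times$ commute with filtered colimits of unital algebras.

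Let $(V,\pi)$ be a finite cycle with $V\neq0$. Choose an $R$-submodule $V'\subset V^*$ of at most countable dimension which separates the points of $V$, and such that all $k_j$ lie in $V\otimes V'\otimes B$. Two such spaces admit dual bases, so $V\otimes V'\cong M_N$ for some $N\le\infty$. Thus the pair $(\pi,\rho)$ defines a class in $kk(A,V\otimes V'\otimes B)=kk(A,B)$. The identification is induced by any rank one idempotent, so the class does not change if $V'$ is enlarged or a trivial cycle is added. By Lemma \ref{lem:finite} we obtain a natural additive map
\[
\kappa:G(B)\to kk(A,B),\qquad\kappa\{f\}=j(f).
\]

If $e\in M_NC$ is an idempotent, then $(V,\rho+k)\mapsto(V^N,\rho^N+k\otimes e)$ defines an additive map $G(B)\to G(B\otimes C)$, $x\mapsto x\cdot e$. Under $\kappa$ it corresponds to composition with $B\otimes[e]$, where $[e]\in kk(\ell,C)$.

\section{The dual algebra}\label{sec:dual}

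Fix the free module $V=R^{(\N)}$ and drop it from the notation for $\cL$ and $\cF$. For $B\in\aha$ put
\[
\cD(B)=\{T\in\cL(B):[T,\rho(a)]\in\cF(B)\text{ for all }a\in R\}.
\]
We have $\cD(M_NB)=M_N\cD(B)$, and natural homomorphisms $\cD(B)\otimes C\to\cD(B\otimes C)$. We use the latter to multiply $K$-theory classes of $\cD(B)$ by those of $C$.

\begin{lem}\label{lem:exact}
The functor $\cD$ preserves extensions.
\end{lem}
\begin{proof}
Since $V$ is free, $H^1(R,\cL(B))=\operatorname{Ext}^1_R(V,V_B)=0$. So there is an exact sequence
\[
0\to\Hom_R(V,V_B)\to\cD(B)\to\Der(R,\cF(B))\to0.
\]
The outer terms are exact functors of $B$, because $V$ and $\Omega^1R$ are projective.
\end{proof}

Let $B$ be unital. An element $u\in\mathrm{GL}_N(\cD(B))$ gives a cycle $(V^N,u\rho^Nu^{-1})$. Block sums go to direct sums, and multiplying $u$ by an elementary matrix changes the cycle by a homotopy. We obtain a homomorphism
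\[
\alpha:K_1\cD(B)\to G^\times(B).
\]
It is natural for all homomorphisms between unital algebras, and commutes with multiplication by idempotents $e\in M_NC$.

\begin{lem}\label{lem:theta}
There is $\theta\in K_1\cD(A)$ with $\alpha(\theta)=\{\id_A\}$.
\end{lem}
\begin{proof}
Write $A\otimes A=(1\otimes A)\oplus\Omega^1A$ as right modules. The projection onto the first summand lies in $\cF(A,A)$. The left action of $A$ is triangular, with diagonal entries $\id_A$ and the action $\omega$ on $\Omega^1A$. Hence $\pi=0\oplus\omega$ is a cycle on the $R$-module $A$.

A rotation carries $\id_A\oplus0\oplus\omega$ to $0\oplus\id_A\oplus\omega$. Scaling the off-diagonal entry of the left action carries the latter to a trivial cycle. Thus $\{\id_A\}+[\pi]=0$.

The $R\otimes A^{\op}$-module defined by $\pi$ is finitely generated projective. So is the $R$-module $A$. By the Eilenberg swindle, after adding the trivial cycle on $V$ we may assume that $\pi$ is a cycle on $V$, and that $\pi=u\rho u^{-1}$ for an invertible $u\in\cL(A)$. Then $u^{\pm1}\in\cD(A)$. Take $\theta=[u^{-1}]$.
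\end{proof}

Nonpositive $K$-theory satisfies excision. By Lemma \ref{lem:exact} we may therefore define
\[
H(B)=\colim_{m\ge1}K_{1-m}\cD(\Omega^mB),
\]
using the boundary maps of the extensions $\Omega C\to PC\to C$. For unital $B$ we also have a boundary map $\partial:K_1\cD(B)\to K_0\cD(\Omega B)\to H(B)$.

The functor $H$ is half exact, split exact and $M_2$-stable. If $C=PC'$, then $PC\to C$ is split by the homomorphism $f(s)\mapsto f(st)$. Hence $H(PB)=0$, and $H$ is homotopy invariant. By Subsection \ref{subsec:kk}, $H\circ M_\infty$ extends to $kk$. Define
\[
\beta:kk(A,B)\to H(M_\infty B),\qquad\beta(\xi)=\xi_*(\iota_*\partial\theta).
\]

We now construct a left inverse. Let $\tau\in K_{-1}(\Omega)$ be the boundary of $[1]\in K_0(\ell)$, and put
\[
\Pi=\tilde\Omega[z,z^{-1}],\qquad b=\tau\cdot[z]\in K_0(\sigma\Omega)\subset K_0(\Pi).
\]
The class $b$ generates $KH_0(\sigma\Omega)=\Z$, and $j(\sigma\Omega)\cong j(\ell)$ is a summand of $j(\Pi)$. So there is $\epsilon\in kk(\Pi,\ell)$ with $\epsilon\circ b=\id$. Fix an expression of $b$ as a difference of two idempotents. It defines a map $G^\times(B)\to G^\times(B\otimes\Pi)$, which we call multiplication by $b$.

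The extension $\cD(\Omega C)\to\cD(PC)\to\cD(C)$ receives a map from $\Omega\cD(C)\to P\cD(C)\to\cD(C)$. Products in $K$-theory are compatible with boundary maps, so $\partial$ and the transition maps of $H$ are multiplication by $\tau$, up to sign (cf. \cite[Section 4]{cv}). Consider the maps
\begin{equation}\label{map:bott}
K_{1-m}\cD(\Omega^mB)\to K_1\cD(\tilde B\otimes\Pi^{\otimes m}),\qquad x\mapsto\pm x\cdot[z_1]\cdots[z_m].
\end{equation}
For suitable signs, depending only on $m$, they carry $\partial$ and the transition maps to multiplication by $b$. We obtain natural maps
\begin{equation}\label{map:alphabar}
\bar\alpha:H(B)\to\colim_mG^\times(\tilde B\otimes\Pi^{\otimes m})\to kk(A,B).
\end{equation}
Here the colimit is taken along multiplication by $b$, and the first map is \eqref{map:bott} followed by $\alpha$. The second is $\kappa$, followed by $\epsilon$ on each factor $\Pi$, starting with the last, and by the projection $j(\tilde B)\to j(B)$. For unital $B$ we have $\bar\alpha\partial=\kappa\alpha$ by construction.

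\begin{prop}\label{prop:retract}
For every $B\in\aha$ and $\xi\in kk(A,B)$, we have $\bar\alpha\beta(\xi)=j(\iota)\circ\xi$.
\end{prop}
\begin{proof}
The transformation $j(\iota)^{-1}\bar\alpha:H\circ M_\infty\to kk(A,-)$ is natural on $\aha$, and hence on $kk$. It sends $\iota_*\partial\theta$ to $\kappa\alpha(\theta)=\id_{j(A)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:compact}]
By Proposition \ref{prop:retract}, $kk(A,B)$ is a natural retract of the middle term of \eqref{map:alphabar} evaluated at $M_\infty B$. That functor commutes with filtered colimits.
\end{proof}

For a functor $F$ with values in abelian groups, put $NF(B)=\ker(\ev_0:F(B[t])\to F(B))$.

\begin{prop}\label{prop:destab}
Let $B$ be properly infinite. Assume that $NK_0\cD(B')=0$ for every algebra $B'=B[t_1,\dots,t_r,z_1^{\pm1},\dots,z_s^{\pm1}]$. Then $\kappa:G(B)\to kk(A,B)$ is surjective, and any two homomorphisms $f,g:A\to B$ with $j(f)=j(g)$ satisfy $\{f\}=\{g\}$.
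\end{prop}
\begin{proof}
For $i\le0$, consider multiplication by $[z]$,
\[
K_{i-1}\cD(B')\to K_i\cD(B'[z^{\pm1}]).
\]
Its composite with the boundary map of the Toeplitz extension of $B'[z^{\pm1}]$ by $M_\infty B'$ is $\pm\iota_*$. Since $\gamma_*\iota_*=\id$, it is injective. By induction, $K_i\cD(PB')=0$ for all $i\le0$ and all $B'$.

Each extension $\Omega PC\to PPC\to PC$ splits. Hence $K_i\cD(P\Omega^mB)$ is a summand of $K_i\cD(P^{m+1}B)=0$. So all transition maps of $H(B)$ are isomorphisms, and $H(B)=K_0\cD(\Omega B)$. Now use the exact sequence of the extension $\Omega B\to B[t]\to B\times B$. It shows that $\partial:K_1\cD(B)\to H(B)$ is onto, and that its kernel consists of the elements $\ev_1y-\ev_0y$ with $y\in K_1\cD(B[t])$. These are killed by $\alpha$.

Given $\xi$, write $\gamma_*\beta(\xi)=\partial u$. By Proposition \ref{prop:retract}, $\kappa\alpha(u)=j(\gamma\iota)\xi=\xi$. Next, $\gamma_*\beta(j(f))=\partial f_*\theta$. So if $j(f)=j(g)$, then $\{f\}=\alpha(f_*\theta)=\alpha(g_*\theta)=\{g\}$.
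\end{proof}

\section{Good compactifications}\label{sec:comp}

In this section, categories are $\ell$-linear idempotent complete stable $\infty$-categories, or equivalently dg categories up to Morita equivalence. Quotients and tensor products are idempotent completed. We write $\Fun$ for exact $\ell$-linear functors and $\langle S\rangle$ for the thick subcategory generated by $S$.

\begin{defi}\label{defi:good}
A \emph{good compactification} of $A$ consists of a smooth and proper category $\cX$, objects $S,O\in\cX$ and an equivalence $\cX/\langle S\rangle\simeq\Perf A$, such that the following hold.
\begin{enumerate}
\item[i)] $\cX$ has a finite semiorthogonal decomposition whose components are admissible subcategories of derived categories of smooth projective varieties.
\item[ii)] $\Hom(S,S[n])=0$ for $n<0$, and $E_0=\End(S)$ is a separable algebra.
\item[iii)] $\Hom(O,S[n])=0$ for $n\ne0$, and $\Hom(O,S)$ is a faithful $E_0$-module.
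\end{enumerate}
\end{defi}

The condition is Morita invariant. Note that if $D$ is a separable algebra, then $\Perf D$ satisfies i), using Severi--Brauer varieties \cite{ber}.

\begin{ex}\label{ex:curve}
Let $\ell$ be perfect and $A$ the coordinate ring of a smooth affine curve with smooth completion $X$. Take $\cX=\Perf X$ and $O=\cO_X$, and let $S$ be the structure sheaf of the reduced boundary.
\end{ex}

\begin{ex}\label{ex:loc}
Let $\ell$ be perfect, $\Lambda$ a finite dimensional hereditary algebra, and $\Sigma$ a finite set of maps between finitely generated projective modules. The universal localization $\Lambda_\Sigma$ \cite{sch} is finitely presented and quasi-free. By \cite{bd,nr}, $\Perf\Lambda_\Sigma$ is the quotient of $\cX=\Perf\Lambda$ by the thick subcategory generated by the cones of $\Sigma$. By \cite{bru}, this subcategory consists of the complexes with cohomology in an abelian, extension closed subcategory $\mathcal W$ of finite dimensional modules. Let $S$ be the sum of the composition factors in $\mathcal W$ of the kernels and cokernels of the maps in $\Sigma$, and let $O=\Lambda$. This is a good compactification. Up to Morita equivalence, the algebras $\Lambda_\Sigma$ include the path algebras and Leavitt path algebras of all finite graphs.
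\end{ex}

Let $B$ be unital. Put $\cM(B)=\langle B^{(\N)}\rangle$, inside the derived category of $B$, and $\cQ(B)=\cM(B)/\Perf B$. The endomorphism complex of $V_B$ in $\cQ(B)$ is the cone of $V_B\otimes_B\Hom_B(V_B,B)\to\End_B(V_B)$, that is, $\cL(B)/\cF(B)$.

Regard $V_B$ as an object of $\Fun(\Perf R,\cQ(B))$, and let $\cP(B)$ be the thick subcategory it generates. Its endomorphisms there are computed by $H^*(R,\cL(B)/\cF(B))$. This vanishes in positive degrees, because $H^1(R,\cL(B))=0$ and $R$ is quasi-free. In degree zero it is $\cD(B)/\cF(B)$. Hence $\cP(B)\simeq\Perf(\cD(B)/\cF(B))$. Moreover $\cF(B)$ is a union of square zero extensions of the algebras $M_NB$, so $K_0\cF(B)=K_0(B)$. We obtain a natural exact sequence
\begin{equation}\label{seq:dp}
K_0(B)\to K_0\cD(B)\to K_0\cP(B).
\end{equation}

If $A$ has a good compactification, its product with $\Perf\ell$ is one for $R$. Let $(\cX,S,O)$ be the latter. Put $E=\RHom(S,S)$, and let $\cN(B)$ be the derived category of those $E$-$B$-bimodules which are perfect over $B$. The next lemma is a version with coefficients of an argument of Keller and Nicol\'as \cite{kn}.

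\begin{lem}\label{lem:weights}
There is a natural surjection $K_0(E_0^{\op}\otimes B)\to K_0\cN(B)$. The object $\RHom(O,S)\otimes B$ generates $\cN(B)$ as a thick subcategory.
\end{lem}
\begin{proof}
Since $E_0$ is separable, $E$ has a strictly unital minimal $A_\infty$-model $E_0\oplus\bar E$ in $E_0$-bimodules, with $\bar E$ in degrees $\ge1$. The operation $m_n$ has degree $2-n$, so the projection onto $E_0$ is an augmentation. Through it, each finitely generated projective $E_0^{\op}\otimes B$-module $Q$ becomes an object of $\cN(B)$.

Let $N\in\cN(B)$. By separability it is perfect over $E_0^{\op}\otimes B$. After a shift, represent it over this ring by a complex of finitely generated projectives in degrees $-d,\dots,0$, with $Q$ in degree $0$. The reduced bar resolution exhibits the mapping complex from $Q$ to $N$ in $\cN(B)$ as the limit of a tower with layers
\[
\RHom_{E_0^{\op}\otimes B}\big(\bar E[1]^{\otimes_{E_0}n}\otimes_{E_0}Q,N\big)\qquad(n\ge0).
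\]
The first argument is a sum of projectives placed in degrees $\ge0$. So the layers have no cohomology in positive degrees, and the inclusion $Q\to N$ lifts to $\cN(B)$. The cone of the lift is represented by a shorter complex. By induction, $N$ is a finite extension of shifts of modules such as $Q$.

This proves the first assertion, and shows that $E_0\otimes B$ is a generator. The case $d=0$, $B=\ell$ shows that $\RHom(O,S)$ is isomorphic to the faithful $E_0$-module $\Hom(O,S)$. Some power of the latter has $E_0$ as a summand.
\end{proof}

\begin{prop}\label{prop:boundary}
For unital $B$ there are natural homomorphisms
\[
K_0(E_0^{\op}\otimes B)\to K_0\cP(B)\to K_{-1}(\cX^{\op}\otimes\Perf B)
\]
such that the image of the first contains the kernel of the second.
\end{prop}
\begin{proof}
Because $\cX$ is smooth and proper, $\Fun(\cX,-)\simeq\cX^{\op}\otimes-$ \cite{bgt,toen}. Hence
\[
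\Fun(\cX,\Perf B)\to\Fun(\cX,\cM(B))\to\Fun(\cX,\cQ(B))
\]
is exact. The middle term has zero $K$-theory by the Eilenberg swindle. So $K_0$ of the last term is $K_{-1}(\cX^{\op}\otimes\Perf B)$. Restriction along $q:\cX\to\Perf R$ embeds $\cP(B)$ as a thick subcategory of the last term. This gives the second map.

For an $E$-$B$-bimodule $N$, put $\Gamma N=\RHom(S,-)\otimes^L_EN$. For $M\in\Fun(\cX,\cM(B))$ define $LM$ by the triangle
\begin{equation}\label{tri}
\Gamma(M(S))\to M\to LM.
\end{equation}
The formula for morphisms in a quotient category gives
\[
L(\RHom(X,-)\otimes B^{(\N)})=\RHom_R(qX,q-)\otimes B^{(\N)}.
\]
The functors $\RHom(X,-)\otimes B^{(\N)}$ generate $\Fun(\cX,\cM(B))$. Therefore $LM$ always lies in $\cH=\langle V_B\rangle\subset\Fun(\Perf R,\cM(B))$. The category $\cH$ maps to $\cP(B)$, and $K_0\cH=0$ by the swindle.

Take $M=\RHom(O,-)\otimes B$, which vanishes in $\Fun(\cX,\cQ(B))$. Then \eqref{tri} shows that $\Gamma(\RHom(O,S)\otimes B)$ takes values in $\cM(B)$ and that its image lies in $\cP(B)$. By Lemma \ref{lem:weights}, $\Gamma$ induces a functor $\cN(B)\to\cP(B)$. This gives the first map.

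Finally let $Y\in\cP(B)$ represent an element of the kernel. By Thomason's theorem on dense subcategories \cite{tho}, $Y$ is the image of some $M\in\Fun(\cX,\cM(B))$. Since $Y(S)=0$, we have $M(S)\in\cN(B)$. By \eqref{tri}, $[Y]=[\Gamma(M(S))]$ in $K_0\cP(B)$. Lemma \ref{lem:weights} finishes the proof.
\end{proof}

\begin{coro}\label{coro:reg}
If $A$ has a good compactification and $B$ is geometrically $K$-regular, then $NK_0\cD(B)=0$.
\end{coro}
\begin{proof}
By Zariski descent, $NK_*(\Perf Y\otimes\Perf B)=0$ for every smooth variety $Y$. By additivity the same holds with $\cX^{\op}$ or $\Perf E_0^{\op}$ in place of $\Perf Y$. Since $NF(B)$ is a natural summand of $F(B[t])$, Proposition \ref{prop:boundary} gives $NK_0\cP(B)=0$. Now apply \eqref{seq:dp}.
\end{proof}

\section{The classification theorem}\label{sec:main}

\begin{thm}\label{thm:main}
Under the hypotheses of Theorem \ref{intro:bij}, the map $j:\cV(A,B)\to kk(A,B)$ is an isomorphism of groups.
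\end{thm}
\begin{proof}
Proposition \ref{prop:destab} applies to $B$, by Corollary \ref{coro:reg}. It remains to replace cycles by homomorphisms.

By Proposition \ref{prop:embed} there is an injective representation $\phi$ of $R=A\times\ell$ on a finitely generated projective $B$-module $M$. Let $W$ be an $R$-module with action $\rho$, and $e\in W\otimes W^*$ an idempotent. Choose finite rank idempotents $e\ll q'\ll q\ll p$. Lemma \ref{lem:dense}, applied to $(pW)_B$, gives $i:W_B\to M$ and $r:M\to W_B$ with $r\phi(a)i=pap$ for $a\in R_{5c}$. By Lemma \ref{lem:surgery} there is a representation $\psi$ of $R$ on $M$ for which $(i,r)$ is a chart over $e$. By Lemma \ref{lem:transplant}, each cycle $\pi=\rho+k$ with $k$ supported on $e$ gives a representation
\[
\psi_\pi=\psi+ikr
\]
of $R$ on $M$. The same holds over $B[t]$.

\emph{Surjectivity.} Let $\xi\in kk(A,B)$. Write $\xi=\kappa[\pi]$ for a finite cycle $(W,\rho+k)$, and choose $e$ supporting $k$. The maps
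\[
i_t=\begin{bmatrix}1-t^2\\ ti\end{bmatrix},\qquad r_t=\begin{bmatrix}1-t^2&(2t-t^3)r\end{bmatrix}
\]
form a chart over $e$ from $\rho$ to $\rho\oplus\psi$, because $(1-t^2)^2+t(2t-t^3)=1$. So $(\rho\oplus\psi)+i_tkr_t$ is a homotopy from $\pi\oplus\psi$ to $\rho\oplus\psi_\pi$. Hence $[\pi]+\{\psi\}=\{\psi_\pi\}$, and $\xi=j(\psi_\pi)-j(\psi)$. By Proposition \ref{prop:group} the image of $\cV(A,B)$ is a subgroup, so it contains $\xi$.

\emph{Injectivity.} Every element of $\cV(A,B)$ is given by a nonzero homomorphism $A\to B$. Let $f,g$ be two of these with $j(f)=j(g)$, so that $\{f\}=\{g\}$. By Lemma \ref{lem:finite} there are a module $W$ and a chain of finite homotopies from $\rho+\varepsilon_0\otimes f$ to $\rho+\varepsilon_1\otimes g$. Here $\varepsilon_0$ and $\varepsilon_1$ are rank one idempotents annihilated on both sides by $\rho(A)$.

Choose $e$ supporting $\varepsilon_0$, $\varepsilon_1$ and the whole chain, and apply $\pi\mapsto\psi_\pi$. By \eqref{eq:chart}, $i\varepsilon_0$ and $\varepsilon_0r$ identify $B$ with a summand of $M$ which is orthogonal to $\psi(A)$, and likewise for $\varepsilon_1$. Thus, up to summands on which $A$ acts by zero, $\psi\oplus f$ and $\psi\oplus g$ are joined by a chain of homomorphisms $h:A\to\End_{B[t]}(M[t])$.

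These need not be unital. But $K_0(B[t])=K_0(B)$, so each module $h(1)M[t]$ becomes extended from $B$ after adding a free module of finite rank. Let $\chi$ represent an element of $\cV(A,B)$. Its underlying module has free summands of every finite rank. Hence $h\oplus\chi$, restricted to the image of $1_A$, is a homotopy of representations. Therefore $[\psi\oplus\chi]+[f]=[\psi\oplus\chi]+[g]$ in $\cV(A,B)$, and $[f]=[g]$ by Proposition \ref{prop:group}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:bij}]
Homomorphisms $A\to B$ which define isomorphic representations are $M_2$-homotopic, by a rotation as above. So two nonzero homomorphisms with the same class in $\cV(A,B)$ are $M_2$-homotopic. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
Both algebras are geometrically $K$-regular. By Theorem \ref{intro:bij} there are nonzero homomorphisms $f$ and $g$ inducing $\xi$ and $\xi^{-1}$. Their composites are nonzero, and so they are $M_2$-homotopic to the identities.

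Suppose that $\xi[1_A]=[1_B]$. Then $f(1)B\cong B$ and $g(1)A\cong A$, so we may choose $f$ and $g$ unital. By Theorem \ref{thm:main}, $gf$ is homotopic to a representation on $A$ which is isomorphic to the identity, that is, to an inner automorphism. The same holds for $fg$. Hence $f$ has both a left and a right inverse in the homotopy category of unital algebras.
\end{proof}

\begin{lem}\label{lem:uct}
Let $\ell$ be algebraically closed and $A$ Morita equivalent to an algebra of Example \ref{ex:loc}. If $B\in\aha$ and $KH_*(B)=0$, then $kk(A,B)=0$.
\end{lem}
\begin{proof}
Here $\cX$ has a full exceptional collection and $E_0$ is a product of matrix algebras. So the outer terms of Proposition \ref{prop:boundary} are finite sums of copies of $K_0$ and $K_{-1}$.

We have $KH_*(B\otimes\Pi^{\otimes m})=0$ for all $m$. Hence for $i\le0$, each element of $K_i(B\otimes\Pi^{\otimes m})$ is killed by a power of $\tau$, and thus by a power of $b$. The maps of Proposition \ref{prop:boundary} and of \eqref{seq:dp} commute with tensoring with finitely generated projective $\Pi$-modules. Apply them to $\tilde B\otimes\Pi^{\otimes m}$ and split off the summands coming from $\Pi^{\otimes m}$. We find that each element of $K_0\cD(B\otimes\Pi^{\otimes m})$ is killed by a power of $b$.

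Every element in the image of \eqref{map:bott} is the product of such an element with $[z_m]$. Hence $\bar\alpha=0$ on $H(B)$. Apply this to $M_\infty B$ and use Proposition \ref{prop:retract}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:loc}]
The condition is necessary because $A$ and $B$ are $K$-regular.

For the converse, use the compactification of Example \ref{ex:loc}. The category $\langle S\rangle$ has a bounded $t$-structure whose heart has finite length and finitely many simple objects. By \cite{agh,bar} and d\'evissage, its $K$-theory is a finite free $K(\ell)$-module. So $KH(A)=K(A)$ is the cofiber of a map $K(\ell)^s\to K(\ell)^r$. The complex $\Z\otimes_{K(\ell)}K(A)$ is then $\Z^s\to\Z^r$, and its homology groups are $K_0(A)$ and $\bar K_1(A)$. Choose decompositions
\[
K_0(A)=\Z^u\oplus\bigoplus_\nu\Z/n_\nu,\qquad\bar K_1(A)=\Z^v,
\]
and put $C=\ell^u\oplus\bigoplus_\nu L_{n_\nu+1}\oplus\sigma^v$, where $L_n$ is the Leavitt algebra.

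Represent the generators of $K_0(A)$ by nonzero idempotents, and those of $\bar K_1(A)$ by invertible matrices. If $[e]$ has order $n$, then $eA\cong(eA)^{n+1}$, so there is a unital map $L_{n+1}\to eAe$. We obtain a homomorphism $h:C\to M_NA$. Since $KH(L_{n+1})=K(\ell)/n$ and $KH(\sigma)=K(\ell)[1]$, the map $\Z\otimes_{K(\ell)}KH(h)$ is an equivalence. The modules are connective, so $KH(h)$ is an equivalence too.

Let $Y$ be the cone of $j(h)$; then $KH_*(Y)=0$. We have $kk_*(A,Y)=0$ by Lemma \ref{lem:uct}. Also $kk_*(C,Y)=0$, because $j(C)$ lies in the triangulated subcategory generated by $j(\ell)$ \cite{cm1}. Hence $Y=0$, and $j(h)$ is an isomorphism.

Make the same construction for $B$, transporting the generators by the given isomorphisms. This yields a $kk$-equivalence from $A$ to $B$ which preserves the class of the unit. Now apply Theorem \ref{intro:main}.
\end{proof}

\section{Simple algebras attached to curves}\label{sec:jac}

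Let $X$ be a smooth, projective, geometrically connected curve with two distinct rational points $o$ and $\infty$. Let $C=\cO(X\setminus\{\infty\})$, and let $\mathfrak m\subset C$ be the ideal of $o$. The free product $T=C*\ell[y]$ is quasi-free. Its augmentation ideal $I=\mathfrak mT\oplus yT$ is a finitely generated projective right module. Let $A_X$ be the universal localization of $T$ at the inclusion $I\to T$. For $X=\mathbb P^1$ this is the Leavitt algebra $L_2$.

\begin{prop}\label{prop:jac}
The algebra $A_X$ satisfies the hypotheses of Theorem \ref{intro:main}, and $K_0(A_X)\cong\Pic^0(X)$.
\end{prop}
\begin{proof}
Put $A=A_X$. It is finitely presented and quasi-free. By \cite{bd,nr}, $\Perf A=\Perf T/\langle T/I\rangle$. This is nonzero because $T$ is infinite dimensional.

\emph{The compactification.} Let $\cX$ be the bounded derived category of tuples $(\cF,W,z,y)$, where $\cF$ is a coherent sheaf on $X$, $W$ a finite dimensional vector space, and $z,y:W\otimes\cO_X\to\cF$. It is obtained by gluing $\Perf X$ and the exceptional object $w=(z\cO_X\oplus y\cO_X,\ell)$, so it is smooth and proper and satisfies i) of Definition \ref{defi:good}. Put
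\[
S_1=(\cO_\infty,0),\qquad S_2=w/z\cO_X,\qquad S_3=w/(z\cO_X(-o)\oplus y\cO_X).
\]
Thus $S_2=(\cO_X,\ell,0,1)$ and $S_3=(\cO_o,\ell,1,0)$. From these descriptions, $\End(S_h)=\ell$ and $\Hom(S_h,S_l)=0$ for $h\neq l$. So $S=S_1\oplus S_2\oplus S_3$ satisfies ii). Condition iii) holds for $O=(\cL^{-1},0)$, with $\cL$ a line bundle of large degree.

Killing $S_1$ removes $\infty$. Killing $S_2$ then inverts $z$ and gives $\Perf T$. The image of $S_3$ is $T/I$. So this is a good compactification of $A$.

\emph{The Grothendieck group.} We have $K_{-1}\langle S\rangle=0$ by \cite{agh}. Hence $K_0(A)$ is the quotient of $\Z[w]\oplus\Z[\cO_X]\oplus\Pic(X)$ by the elements
\[
[\infty],\qquad[w]-[\cO_X],\qquad[w]-2[\cO_X]+[o].
\]
This is $\Pic(X)/\Z[\infty]\cong\Pic^0(X)$.

\emph{Simplicity.} Each $\lambda\in\Hom_T(I,T)$ gives an element $\hat\lambda\in A$ with $\hat\lambda v=\lambda(v)$ for $v\in I$. These elements and $T$ generate $A$. Hence for each $a\in A$, the set $aI^N$ lies in the image of $T$ when $N$ is large. If $a\ne0$ this set is nonzero, since $IA=A$.

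Choose $g\in\mathfrak m^{-1}$ with a pole at $o$. There are $y^*,\hat g\in A$ such that
\[
y^*fy=f(o),\qquad\hat gfy=g\cdot(f-f(o))y\qquad(f\in C).
\]
The scalar $y^*\hat g^nfy$ is nonzero if $f$ vanishes to order exactly $n$ at $o$. So these functionals separate the points of $C$. Let $f_0=1,f_1,\dots$ be a basis of $C$ and put $s_h=f_hy$. It follows that for each $m$ there are $t_0,\dots,t_m\in A$ with $t_hs_l=\delta_{hl}$ for $h,l\le m$. In particular $A$ is not a division ring.

The nonempty words in the $s_h$ form a basis of $Ty$. For such a word $\alpha$, let $\alpha^*$ be the reversed word in the $t_h$. If $\alpha$ and $v\in Ty$ involve only indices below $m$, then $t_m\alpha^*vs_m$ is the coefficient of $\alpha$ in $v$. For each $a\ne0$ the set $aA$ contains the image of a nonzero element of $Ty$. So there are $x,x'\in A$ with $xax'=1$.

Finally let $a$ be central. Take $\alpha=y^N$ with $N$ so large that $a\alpha$ lies in the image of $Ty$. For large $m$ we get $a=t_m\alpha^*(a\alpha)s_m\in\ell$.
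\end{proof}

\end{document}
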